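\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}
\newtheorem*{Defn}{Definition}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\Qpbar{\overline{\mathbb{Q}}_p}
\def\cO{\mathcal{O}}
\def\cM{\mathcal{M}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cL{\mathcal{L}}
\def\cX{\mathcal{X}}
\def\D{\mathcal{D}}
\def\m{\mathfrak{m}}
\def\til{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}
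\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{$L$-Indistinguishability at Arbitrary Points of Eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the norm one group of a totally definite quaternion algebra. For every point of an eigenvariety of $G$, classical or not, we determine which members of an $L$-packet occur in the overconvergent forms. If one does then all do, except at CM points of slope zero, where the answer is given by an anticyclotomic Selmer group. One implication needs a mild hypothesis, which always holds over $\Q$.
\end{abstract}
\maketitle

\section{Introduction}
Of two representations in the same $L$-packet of an inner form of $\SL_2$, one may be automorphic while the other is not. Labesse and Langlands \cite{LL} determined when this happens. In this article we answer the same question for overconvergent forms of arbitrary $p$-adic weight and arbitrary finite slope.

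Ludwig \cite{L1} discovered that the answer differs from the classical one. For certain definite quaternion algebras over $\Q$ she constructed CM points of critical slope at which a non-automorphic member of the packet gives rise to an overconvergent eigenform; see \cite{L2} for the split group. Johansson and Ludwig \cite{JL} extended this to totally real fields and computed the eigenspaces. These results concern points that come from classical automorphic representations of regular weight. Among such points, non-automorphic members can only appear in positive slope. We will see that at general points there is a second source of $L$-indistinguishable forms, in slope zero, and that it is of a global nature.

Let $F$ be a totally real field of degree $d$, let $p$ be any prime, and let $B/F$ be a totally definite quaternion algebra which is split above $p$. Let $\til G$ be the group of units of $B$ and $G$ the kernel of the reduced norm. Write $\A^p$ for the finite adeles of $F$ away from $p$, and $F_p=F\otimes\Q_p$. By an \emph{$L$-packet} we mean a $\til G(\A^p)$-orbit of irreducible admissible representations of $G(\A^p)$. The weight and the Atkin--Lehner eigenvalues of an overconvergent eigenform of finite slope make up a continuous character $\delta:F_p^\times\to\Qpbar^\times$. The generalized eigenforms for $\delta$, of all tame levels, form an admissible representation $M_\delta$ of $G(\A^p)$.

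\begin{Defn}
Let $m(\pi,\delta)$ be the Jordan--H\"older multiplicity of $\pi$ in $M_\delta$. We say that $\pi$ \emph{occurs at} $\delta$ if $m(\pi,\delta)>0$.
\end{Defn}

The points of the eigenvariety $\D(e)$ of idempotent type $e$ are the pairs $(\lambda,\delta)$ such that $\lambda$ is the system of Hecke eigenvalues of some $\pi$ which occurs at $\delta$ and has $e\pi\neq0$.

A \emph{CM datum} $\xi=(L,\Sigma,\psi)$ consists of a CM extension $L/F$ which is split above $p$, a $p$-adic CM type $\Sigma$, and a $p$-adic anticyclotomic character $\psi$ of $L$, not necessarily algebraic (Definition \ref{datum}). It determines an $L$-packet $\Pi(\xi)$, a character $\delta_\xi$ of slope zero, and signs $\langle\xi,\pi\rangle=\pm1$ which divide $\Pi(\xi)$ into two halves. It also has a Selmer group $\Sel(\xi)$. Apart from a correction for trivial zeros, this is the space of classes in $H^1(L,\psi)$ which are unramified away from $p$ and trivial at $\overline\Sigma$. We will use the condition
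\begin{equation}\tag{H}
L\not\subset F(\mu_{p^\infty}),
\end{equation}
which also appears in \cite{JL}. If some place above $p$ has odd ramification index in $F/\Q$, then it ramifies in every quadratic subextension of $F(\mu_{p^\infty})/F$, so all CM data satisfy (H). This covers $F=\Q$, all $F$ of odd degree, and all $p$ which are unramified in $F$.

\begin{thmn}[Theorem \ref{main}]
Let $\Pi$ be an $L$-packet, let $\delta$ be a character of $F_p^\times$, and let $\Xi$ be the set of CM data $\xi$ with $\Pi(\xi)=\Pi$ and $\delta_\xi=\delta$.
\begin{enumerate}
\item If $\Xi$ is empty, for instance if $\delta$ has positive slope, then either all members of $\Pi$ occur at $\delta$ or none does.
\item If $\Xi$ is not empty and its elements satisfy {\rm(H)}, then $\pi\in\Pi$ occurs at $\delta$ if and only if there is $\xi\in\Xi$ with $\langle\xi,\pi\rangle=1$ or $\Sel(\xi)\neq0$.
\end{enumerate}
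\end{thmn}

Condition (H) is used only to deduce occurrence from $\Sel(\xi)\neq0$, and we do not prove this implication without it. There is no assumption on the weight, the tame level or the residual representation, and $p=2$ is allowed.

Call $\xi$ \emph{regular} if $\psi_v^2\ne1$ and $\psi_v$ is not the cyclotomic character, for all $v\mid p$. For such data we also compute the multiplicity $m^{\rm eig}(\pi,\delta)$ of $\pi$ in the space of genuine eigenforms.

\begin{thmn}[Theorem \ref{eig}]
Let $\xi$ be regular and satisfy {\rm(H)}, and let $\pi\in\Pi(\xi)$. Then
\[
m^{\rm eig}(\pi,\delta_\xi)=\begin{cases}1&\text{if }\langle\xi,\pi\rangle=1,\\ \dim\Sel(\xi)&\text{if }\langle\xi,\pi\rangle=-1.\end{cases}
\]
\end{thmn}

In Section \ref{cons} we recover the theorem of \cite{L1} and determine all points which the two eigenvarieties considered there have in common.

The proof starts by interpolating the formula of Labesse and Langlands over weight space (Theorem \ref{stab}). Only endoscopic terms of slope zero survive. To study these we follow \cite{JL} and view forms on $G$ as coinvariants of forms on $\til G$ under quadratic twists. Roughly speaking, the members of sign $-1$ then occur where a CM family meets a family without CM. The link between such intersections and anticyclotomic Iwasawa modules is due to Mazur, Tilouine and Hida \cite{MT,HT,Hi2}, under residual hypotheses; for weight one see \cite{BD,BDP}. To avoid these hypotheses we run the Taylor--Wiles--Diamond argument \cite{TW,Di} at a point of characteristic zero. Here we use Pan's idea \cite{Pan} of cutting down a very large ultraproduct by Hecke operators; see also \cite{Sch,NT}. Occurrence at the irregular points is obtained by specialization.

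\vspace{3mm}
\textbf{Notation.} We fix an isomorphism $\C\cong\Qpbar$. The field $E\subset\Qpbar$ is a finite extension of $\Q_p$, enlarged whenever necessary. We put $\cO_p=\cO_F\otimes\Z_p$ and write $\A_f$ for the finite adeles of $F$. Class field theory sends uniformizers to geometric Frobenius elements, so the cyclotomic character is $\cyc(a)=N_{F_p/\Q_p}(a)|a|$ on $F_p^\times$. We write $G_v\supset I_v$ for decomposition and inertia groups, and $G_{F,S}$ for the Galois group of the maximal extension unramified outside $S$ and infinity. For a CM extension $L/F$ we denote by $\eta$ its quadratic character and by $L^1$, $L^1_v$, $\A^1_L$ the groups of elements of norm one. The normalized principal series of $\SL_2(F_v)$ are denoted by $I(\theta_v)$; they are multiplicity free. Finally $\pi^g$ is the conjugate of $\pi$ by $g\in\til G(\A^p)$.

\section{Overconvergent forms and a $p$-adic Labesse--Langlands formula}

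Let $\mathcal C$ be the space of functions on $G(F)\backslash G(\A_f)$, with values in some finite extension of $\Q_p$, which are smooth under $G(\A^p)$ and locally $\Q_p$-analytic under $G(F_p)=\SL_2(F_p)$. Let $N_0=\mat1{\cO_p}01$. For $a\in\cO_p\cap F_p^\times$ we have the operator
\[
U_a=\sum_{b\in\cO_p/a^2}\mat1b01\mat a00{a^{-1}}
\]
on $\mathcal C^{N_0}$. The space $M_\delta\subset\mathcal C^{N_0}$ consists of the vectors on which $U_a-\delta(a)$ is nilpotent for all $a$ and zero for $a\in\cO_p^\times$. The \emph{weight} of $\delta$ is $\delta|_{\cO_p^\times}$ and its \emph{slope} is $v_p(\delta(p))$. Consider the forms in $M_\delta$ which are eigenvectors for all $U_a$ and on which almost all spherical Hecke algebras act by the eigenvalues of $\pi$. They form a subrepresentation, and $m^{\rm eig}(\pi,\delta)$ is the Jordan--H\"older multiplicity of $\pi$ in it.

We use the following standard facts; see \cite{Lo,Em} for the first two and \cite{Hi1} for the third.

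\begin{enumerate}[(F1)]
\item Let $h\in C_c^\infty(G(\A^p),\Q)$ and $a\in p\cO_p\cap F_p^\times$. Only finitely many $\delta$ of given weight $\kappa$ and bounded slope have $hM_\delta\neq0$. The sum $\sum_\delta\delta(a)\tr(h|M_\delta)$ over all $\delta$ of weight $\kappa$ is the trace of the compact operator $hU_a$, and is a rigid analytic function of $\kappa$.
\item Call $\kappa$ \emph{classical of type} $k$ if it is a character of finite order times $\prod_\sigma\sigma^{k_\sigma}$, where $\sigma$ runs over the embeddings of $F$ and $k_\sigma\ge0$. If $\delta$ has such a weight and slope less than $\min_\sigma(k_\sigma+1)$, then $M_\delta$ consists of classical forms of weight $\bigotimes_\sigma\Sym^{k_\sigma}$.
\item Let $K\subset G(\A^p)$ be a sufficiently small compact open subgroup, $A$ an $\cO_E$-algebra of finite cardinality and $\kappa:\cO_p^\times\to A^\times$ a continuous character. Let $S(K,A)$ be the image of $\lim U_p^{n!}$ on the locally constant $KN_0$-invariant $A$-valued functions of weight $\kappa$. It is finite projective over $A$, commutes with base change, and can be computed at any Iwahori level at $p$ at which $\kappa$ is defined. Passing to the limit defines $S(K,A)$ for complete noetherian local $A$ with finite residue field. The space $S(K,\cO_E)\otimes\Qpbar$ is the sum of the $M_\delta^K$ of weight $\kappa$ and slope zero.
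\end{enumerate}

We need the classical theory in the following form (see also \cite{HS}).

\begin{thm}[{Labesse--Langlands \cite[\S\S2--7]{LL}}]\label{LL}
Let $L$ run over the CM extensions of $F$ which embed in $B$. To each place $v$ and each character $\theta_v$ of $L^1_v$ one can attach a virtual representation $\Theta_v(\theta_v)$ of $G(F_v)$ with the following properties.
\begin{enumerate}[\rm(a)]
\item If $v$ splits in $L$, then $\Theta_v(\theta_v)=I(\theta_v)$.
\item Let $v$ be finite and non-split. If $B_v$ is a division algebra and $\theta_v^2=1$, then $\Theta_v(\theta_v)=0$. Otherwise the dihedral representations of $\til G(F_v)$ attached to $\theta_v$ have multiplicity free restriction to $G(F_v)$, and $\Theta_v(\theta_v)$ is the sum of the constituents with signs $\pm1$. For $B_v$ split these are supercuspidal if $\theta_v\neq1$, and are the constituents of $I(\eta_v)$ if $\theta_v=1$. Conjugation by $g\in\til G(F_v)$ multiplies $\Theta_v(\theta_v)$ by $\eta_v(\Nrd g)$. For almost all $v$ the spherical constituent of $\Theta_v(1)$ has sign $+1$.
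\item If $v$ is real and $\sigma:L_v\cong\C$, there is a sign $s_\sigma$ such that $\Theta_v(\sigma^{k+1})=s_\sigma\Sym^k$ for all $k\geq0$.
\item $\Theta_v(\theta_v^{-1})=\pm\Theta_v(\theta_v)$, with the minus sign exactly when $B_v$ is a division algebra.
\item The automorphic spectrum of $G$ minus $\frac14\sum_L\sum_\theta\bigotimes_v\Theta_v(\theta_v)$, where $\theta$ runs over the characters of $L^1\backslash\A_L^1$, is invariant under conjugation by $\til G(\A_f)$.
\end{enumerate}
\end{thm}

\begin{defn}\label{datum}
A \emph{CM datum} is a triple $\xi=(L,\Sigma,\psi)$, where
\begin{itemize}
\item $L/F$ is a CM extension in which all $v\mid p$ split, and $\Sigma$ consists of one place of $L$ above each $v\mid p$;
\item $\psi:L^1\backslash\A^1_{L,f}\to\Qpbar^\times$ is a continuous character;
\item at each finite place where $B$ ramifies, $L_v$ is a field and $\psi_v^2\neq1$.
\end{itemize}
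We identify $(L,\Sigma,\psi)$ with its conjugate $(L,\overline\Sigma,\psi^{-1})$.
\end{defn}

For $v\mid p$ we use the place in $\Sigma$ to view $\psi_v$ as a character of $F_v^\times$. Let $s(\Sigma)$ be the product of the $s_\sigma$ over the embeddings $\sigma:L\to\C\cong\Qpbar$ which induce a place of $\Sigma$. Put
\[
\delta_\xi=\cyc^{-1}\prod_{v\mid p}\psi_v,\qquad \Theta_\xi=s(\Sigma)\bigotimes_{v\nmid p\infty}\Theta_v(\psi_v).
\]
By (d) we have $s(\overline\Sigma)=(-1)^ds(\Sigma)$. As $B$ ramifies at an even number of places, $\Theta_\xi$ is well defined. The character $\delta_\xi$ has slope zero because $L^1\backslash\A^1_{L,f}$ is compact. Let $\langle\xi,\pi\rangle\in\{0,\pm1\}$ be the coefficient of $\pi$ in $\Theta_\xi$, so that
\[
\langle\xi,\pi^g\rangle=\eta(\Nrd g)\langle\xi,\pi\rangle.
\]
Call $v\nmid p$ \emph{special} if it splits in $L$ and $\psi_v=|\cdot|^{\pm1}$. At such a place the constituents of $I(\psi_v)$ are $\mathbf 1$ and $\St$. The $\pi$ with $\langle\xi,\pi\rangle\ne0$ and without a Steinberg factor form one $L$-packet, which we call $\Pi(\xi)$.

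Let $\Gamma$ be the quotient of $L^1\backslash\A^1_{L,f}$ by the maximal compact subgroup away from $p$, and then by torsion. Then $\Gamma\cong\Z_p^d$, and $\cO_p^\times\to\Gamma$ has finite kernel and cokernel. The \emph{family} $\cX$ of $\xi$ is the set of data obtained by multiplying $\psi$ by a character of $\Gamma$. We give it the Zariski topology defined by the rings $\cO_E[[\Gamma]][1/p]$. At a place which does not split in $L$, the character $\psi_v$ is constant on $\cX$.

\begin{thm}\label{stab}
For every $\delta$, the function
\[
\pi\longmapsto m(\pi,\delta)-\frac12\sum_{\xi:\ \delta_\xi=\delta}\langle\xi,\pi\rangle
\]
is constant on $L$-packets.
\end{thm}

\begin{proof}
Let $h$ be the difference of an element of $C_c^\infty(G(\A^p),\Q)$ and one of its $\til G(\A^p)$-conjugates. By linear independence of characters it suffices to prove the vanishing of
\[
c(\delta)=\tr(h|M_\delta)-\frac12\sum_{\delta_\xi=\delta}\tr(h|\Theta_\xi).
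\]

Suppose first that $\delta$ has classical weight of type $k$ and slope less than $\min(k_\sigma+1)$. By (F2) and Theorem \ref{LL}(e), $\tr(h|M_\delta)$ is $\frac14$ times a sum over the pairs $(L,\theta)$ with $\theta_\infty=\prod_{\sigma\in\Phi}\sigma^{k_\sigma+1}$ for some CM type $\Phi$. The $p$-adic avatar
\[
\psi(x)=\theta(x)\prod_{\sigma\in\Phi}\sigma(x_p)^{k_\sigma+1}
\]
is a character of $L^1\backslash\A^1_{L,f}$, so its values are units. The characters $\delta_v$ contributed by $\Theta_v(\theta_v)$, for $v\mid p$, are its normalized Jacquet exponents multiplied by $|\cdot|^{-1}\prod_{\sigma\mid v}\sigma^{k_\sigma}$. If $v$ does not split, the only possible exponent is $\eta_v$, and then $v_p(\delta_v(p))=\sum_{\sigma\mid v}(k_\sigma+1)$. If $v$ splits, there is one exponent $\theta_w$ for each $w\mid v$. Since $\psi_w(p)$ is a unit, it gives
\[
v_p(\delta_v(p))=2\sum_{\sigma\in\Phi,\ \sigma\mid\overline w}(k_\sigma+1).
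\]
Our bound on the slope therefore forces all $v\mid p$ to split, and $\Phi$ to be the set of embeddings which induce the chosen set $\Sigma$ of places $w$. In that case $\delta=\delta_\xi$ for $\xi=(L,\Sigma,\psi)$, and the contribution is $\frac14\tr(h|\Theta_\xi)$. Each datum with $\delta_\xi=\delta$ arises exactly twice. Hence $c(\delta)=0$.

For $a\in p\cO_p\cap F_p^\times$ put $J_a(\kappa)=\sum_\delta c(\delta)\delta(a)$, summed over the $\delta$ of weight $\kappa$. This is analytic in $\kappa$. For the first term of $c$ this is (F1). In the second term the level of $h$ bounds the ramification of $L$ and $\psi$ away from $p$, so only finitely many families contribute. Each is finite and flat over weight space, and $\delta_\xi(a)\tr(h|\Theta_\xi)$ is analytic on it.

The operator $h$ has bounded norm for the supremum norm, so $|\tr(h|M_\delta)|\le C$ for a constant $C$ independent of $\delta$. Thus $|J_a(\kappa)|\le Cp^{-\min(k_\sigma+1)}$ for $\kappa$ classical of type $k$. Every classical weight is a limit of classical weights with $\min k_\sigma\to\infty$. So $J_a$ vanishes at all classical weights, and hence identically.

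Finally suppose $c(\delta_0)\neq0$. Choose a linear combination $u$ of elements of $\cO_p\cap F_p^\times$ such that $\delta_0(u)=1$, and $\delta(u)=0$ for the finitely many other $\delta$ with the same weight, no larger slope and $c(\delta)\ne0$. Then $\sum_\delta c(\delta)\delta(u)(\delta(p)/\delta_0(p))^n=0$ for all $n\geq1$. Letting $n\to\infty$ gives $c(\delta_0)=0$, a contradiction.
\end{proof}

\section{Families of CM points}

Let $\xi=(L,\Sigma,\psi)$ be a CM datum with family $\cX$. We also write $\psi$ for the character of $G_L$ corresponding to $x\mapsto\psi(x/\overline x)$. Its conjugate is $\psi^{-1}$, and its restriction to the place of $\Sigma$ above $v$ is $\psi_v$. Let $S_\psi$ consist of the places above $p$ and those where $\psi$ ramifies.

\begin{defn}
The Selmer group $\Sel(\xi)$ is $H^1$ of the mapping fibre $C(\xi)$ of
\[
R\Gamma(G_{L,S_\psi},\psi)\longrightarrow\bigoplus_{w\in\overline\Sigma}R\Gamma(L_w,\psi).
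\]
\end{defn}

If $\psi_v\neq1$ for all $v\mid p$, this is the space of classes in $H^1(L,\psi)$ which are unramified away from $p$ and trivial at $\overline\Sigma$.

\begin{lem}\label{selmer}
\begin{enumerate}
\item The set $D\subset\cX$ where $\Sel$ is non-zero is locally the zero set of one function.
\item Suppose $\Sel(\xi)=0$. Then $\psi_v\neq\cyc$ for all $v\mid p$. Moreover, either $\psi_v\neq1$ for all $v\mid p$, or $\psi=1$ and $F$ has only one place above $p$.
\end{enumerate}
\end{lem}

\begin{proof}
The global and local Euler characteristics are both $-d$, so that of $C(\xi)$ is zero. Clearly $H^0(C(\xi))=0$. As $\psi\neq\cyc$, Poitou--Tate duality shows that
\begin{equation}\label{PT}
H^2(G_{L,S_\psi},\psi)\longrightarrow\bigoplus_{w\mid p}H^2(L_w,\psi)
\end{equation}
is surjective, so $H^3(C(\xi))=0$. The complexes $C(\xi)$ are the fibres of a perfect complex on $\cX$ \cite{Nek}. That complex is thus locally given by a square matrix in degrees $1$ and $2$, and $D$ is the zero set of its determinant.

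If $\Sel(\xi)=0$, then $C(\xi)$ is acyclic. In degree $0$ this says that $H^0(L,\psi)=\bigoplus_{\overline\Sigma}H^0(L_w,\psi)$, which is the last assertion. In degree $2$, together with \eqref{PT}, it gives $H^2(L_w,\psi)=0$ for $w\in\Sigma$, that is, $\psi_v\neq\cyc$.
\end{proof}

\begin{lem}\label{codim}
The irregular data form a closed subset of $\cX$ of codimension at least $\min(2,d)$. If $d=1$, then $\xi$ is regular unless $\psi_p^2=1$.
\end{lem}

\begin{proof}
For the first claim we show that the closure of the image of $F_v^\times$ in $\Gamma$ has rank at least $\min(2,d)$, for each $v\mid p$. The units suffice unless $F_v=\Q_p$ and there is another place above $p$. In that case take $\alpha\in L^1$ of infinite order which is a unit away from $v$. In $\Gamma$, its component at $v$ is inverse to its component in $\prod_{v'\mid p,\,v'\neq v}\cO_{v'}^\times$. The latter has infinite order modulo $\cO_v^\times$.

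If $d=1$ and $\psi_p=\cyc$, then $\psi$ is the avatar of a complex character $\theta$ of $L^1\backslash\A_L^1$ with $\theta_p=|\cdot|$. This is impossible, as $\theta$ is unitary.
\end{proof}

\begin{lem}\label{unique}
Assume that $\xi$ is regular or that $\Sel(\xi)=0$. Then $\eta$ is the only non-trivial character in $\eta\oplus\Ind\psi$ which is trivial at all $v\mid p$. If $\langle\xi,\pi\rangle\langle\xi',\pi\rangle\neq0$ for some $\pi$, then $\xi'=(L,\Sigma',\psi)$ for some $\Sigma'$. If in addition $\xi$ is regular and $\delta_{\xi'}=\delta_\xi$, then $\xi'=\xi$.
\end{lem}

\begin{proof}
By Lemma \ref{selmer}, either $\psi=1$ or all $\psi_v$ with $v\mid p$ are non-trivial. A character contained in $\Ind\psi$ restricts to $\psi$ on $G_L$, and the first claim follows. The Satake parameters of $\pi$ determine $\eta\oplus\Ind\psi$ by the Chebotarev theorem. Hence $\xi'$ has the same field as $\xi$, and the same character up to inversion. Changing $\Sigma$ at $v$ inverts $\psi_v$, which changes $\delta_\xi$ if $\psi_v^2\ne1$.
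\end{proof}

Let $\langle\xi,\pi\rangle\neq0$. For $\xi'=(L,\Sigma,\psi')\in\cX$ define a representation of $G(\A^p)$ by
\[
V_\pi(\xi')=\bigotimes_{v\text{ split}}I(\psi'_v)\otimes\bigotimes_{v\text{ non-split}}\pi_v .
\]
It is multiplicity free, and each constituent $\pi'$ has $\langle\xi',\pi'\rangle=\langle\xi,\pi\rangle$. The representation $\pi$ is a constituent of $V_\pi(\xi)$.

\begin{lem}\label{closed}
The set $Z_\pi$ of $\xi'\in\cX$ such that all constituents of $V_\pi(\xi')$ occur at $\delta_{\xi'}$ is closed.
\end{lem}

\begin{proof}
Fix a small level $K$, and let $\mathcal H$ be the algebra generated by the Hecke algebra of $K$ and the $U_a$. Let $U_a$ act on $V_\pi(\xi')^K$ by $\delta_{\xi'}(a)$. These $\mathcal H$-modules are the fibres of a finite free module over $\cO_E[[\Gamma]][1/p]$. By (F3), so are the spaces of forms of slope zero with the weight of $\delta_{\xi'}$. The semisimplification of the first fibre embeds in that of the second if and only if, for each element of $\mathcal H$, the first characteristic polynomial divides the second. Divisibility of monic polynomials is a closed condition. Now intersect over all $K$.
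\end{proof}

\begin{prop}\label{plus}
If $\langle\xi,\pi\rangle=1$, then $\pi$ occurs at $\delta_\xi$.
\end{prop}

\begin{proof}
Let $\xi'\in\cX$ be regular, let $\pi'$ be a constituent of $V_\pi(\xi')$, and let $\eta(\Nrd g)=-1$. Theorem \ref{stab} and Lemma \ref{unique} give $m(\pi',\delta_{\xi'})-m(\pi'^g,\delta_{\xi'})=1$. So $Z_\pi$ contains the regular data. They are dense by Lemma \ref{codim}, hence $Z_\pi=\cX$.
\end{proof}

The next proof is a variant of level raising by Ihara's lemma, as in \cite{Ta}.

\begin{prop}\label{stein}
If $\langle\xi,\pi\rangle\neq0$ and $\pi$ has a Steinberg factor, then $\pi$ occurs at $\delta_\xi$.
\end{prop}

\begin{proof}
Write $\pi=\pi^v\otimes\St$. Let $m_1$ and $m_{\St}$ be the multiplicities of $\pi^v\otimes\mathbf 1$ and $\pi$ in $M_{\delta_\xi}$. We show that $m_{\St}>m_1$. The two representations have the same coefficient in every $\Theta_{\xi'}$. By Theorem \ref{stab}, $m_{\St}-m_1$ is therefore unchanged when we conjugate $\pi$. So we may assume $\langle\xi,\pi\rangle=1$, and then $m_1>0$ by Proposition \ref{plus}.

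Let $K_0,K_1\subset\SL_2(F_v)$ be the maximal compact subgroups containing an Iwahori subgroup $I$. Fix a small level $K^v$ away from $pv$. For a space $V$ of forms of level $K^v$, consider the sum and trace maps
\[
V^{K_0}\oplus V^{K_1}\overset{i}{\longrightarrow}V^I\overset{j}{\longrightarrow}V^{K_0}\oplus V^{K_1}.
\]
First take functions with values in the residue field of $E$, of pro-$p$ Iwahori level at $p$. By strong approximation, $\ker i$ consists of constant functions. As $j$ is the transpose of $i$, its cokernel is dual to $\ker i$. The operator $U_p$ acts on both by its degree, which is zero modulo $p$. By (F3) and Nakayama's lemma, $i$ is then injective and $j$ surjective for $V=M_{\delta_\xi}^{K^v}$. The same holds for its $G(F_v)$-stable direct summands.

Take the summand on which the Bernstein centre at $v$ has the generalized eigenvalues of $\mathbf 1$. It has finite length, so the Hecke algebra of $K^v$ acts on it through a finite-dimensional algebra. Apply a primitive idempotent of this algebra belonging to $\pi^v$. We obtain a summand $V$ whose constituents are $m_1$ copies of $\mathbf 1$ and $m_{\St}$ copies of $\St$. Then $\dim V^{K_0}=\dim V^{K_1}=m_1$ and $\dim V^I=m_1+m_{\St}$. If $m_{\St}\le m_1$, then $ji$ is bijective for $V$, and hence for each subquotient of $V$. But for $\mathbf 1$ it has rank one on a space of dimension two.
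\end{proof}

\section{Hecke algebras at CM points}

Throughout this section $\xi$ is regular or has $\Sel(\xi)=0$. We put $\delta=\delta_\xi$ and $\Pi=\Pi(\xi)$, and let $\Xi$ be the set of data with this character and this packet.

Some member of $\Pi$ occurs at $\delta$, so $\Pi$ and $\delta$ define a character of $\mu_2(\A_f)/\mu_2(F)$. The identity component of the idele class group of $F$ is torsion free, as $F$ is totally real. So this character extends to a character $\omega$ of $\A_f^\times/F^\times$ of finite order. Choose a character $\til\delta$ of $F_p^\times$ with $\til\delta^2=\delta\omega_p$.

Define $\til{\mathcal C}$, $\til M_{\til\delta}$ and $\til S(K,A)$ as in Section 2, using functions on $Y=\til G(F)\backslash\til G(\A_f)$ with central character $\omega$ and the operators $\til U_a=\sum_{b\in\cO_p/a}\mat ab01$. Then $U_a=\omega(a)^{-1}\til U_a^2$, and (F3) holds for $\til G$, also with a nebentypus away from $p$. The group $H$ of Hecke characters $\mu$ of $F$ with $\mu^2=1$ acts on $\til{\mathcal C}$ through multiplication by $\mu\circ\Nrd$. The subgroup $H^p$ of characters trivial on $F_p^\times$ preserves $\til M_{\til\delta}$. The following lemma adapts an observation of \cite{JL}.

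\begin{lem}\label{restr}
Restriction of functions identifies the $H^p$-coinvariants of $\til M_{\til\delta}$ with the summand of $M_\delta$ on which $\mu_2(\A_f)$ acts by $\omega$.
\end{lem}

\begin{proof}
The group $H$ is dual to the profinite group $C=\A_f^\times/F^\times_{\gg0}\A_f^{\times2}$. Hence the $H$-coinvariants of $\til{\mathcal C}$ are the germs of functions along the fibre $Y_1$ of $\Nrd:Y\to C$ over $1$. By the norm theorem, $Y_1=\til G(F)\backslash\til G(F)\A_f^\times G(\A_f)$. An element of $F^\times$ which is a square in $\A_f^\times$ is a square. So functions on $Y_1$ with central character $\omega$ are the same as functions on $G(F)\backslash G(\A_f)$ with central character $\omega|_{\mu_2(\A_f)}$.

For $K\subset\til G(\A^p)$ compact open, $\Nrd K$ has open image in $C$. Thus a germ is determined by its restriction to $Y_1$. Conversely let $f$ be a function on $Y_1$ coming from $\mathcal C$. If $k\in K$ preserves $Y_1$, then $\Nrd k\in\gamma\A_f^{\times2}$ for some $\gamma\in F^\times$ whose valuations are all even. Modulo squares there are finitely many such $\gamma$, and each non-trivial one is a non-square at some finite place. So for small $K$ the element $\gamma$ is a square. Then $k$ is the product of small elements of the centre and of $G(\A^p)$, and it fixes $f$. We can thus extend $f$ to $Y_1K$ by $K$-invariance, and then to $Y$ by zero.

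This extension commutes with $G(F_p)$, and taking $H$-coinvariants is exact. Hence the summand of $M_\delta$ in question is the space of $H$-coinvariants of the sum of the $\til M_{\til\delta'}$ with $\til\delta'^2=\delta\omega_p$. The group $H$ permutes these $\til\delta'$ transitively, with stabilizer $H^p$.
\end{proof}

An automorphic representation of $\til G$ which is trivial at infinity and contributes to the forms of slope zero is not a character. It therefore has an irreducible Galois representation, of determinant $\omega\,\cyc^{-1}$, which is compatible with the local Langlands correspondence away from $p$ \cite{Ca,Ta}. At $v\mid p$ this representation is upper triangular, and the subcharacter is given by the eigenvalues of the $\til U_a$ \cite{Wi}. The contribution of the component at $p$ to slope zero is one-dimensional.

Let $t(g)$ be the operator which acts on each such automorphic representation by the trace of $g\in G_F$. By the Chebotarev theorem it is a limit of Hecke operators $T_v$, so it preserves integral forms. For finite $A$, the module $\til S(K,A)$ embeds in a space of integral forms of this kind tensored with $A$. So $t$ acts on all $\til S(K,A)$ and on $\til M_{\til\delta}$. It is a continuous two-dimensional pseudocharacter of determinant $\omega\,\cyc^{-1}$, and it inherits the following relations from the classical forms.

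\begin{enumerate}[(G1)]
\item Let $v\mid p$, let $\chi_1$ be the character of $G_v$ given by the $\til U_a$, and let $\chi_2=\omega\,\cyc^{-1}\chi_1^{-1}$. Then $t=\chi_1+\chi_2$ on $G_v$, and $t\bigl(\gamma(g-\chi_1(g))(g'-\chi_2(g'))\bigr)=0$ for $\gamma\in G_F$ and $g,g'\in G_v$.
\item For $v\nmid p$ and $g$ in the Weil group at $v$, $t(g)$ acts on $\til M_{\til\delta}$ as the element of the Bernstein centre of $\til G(F_v)$ which gives the trace of $g$ in the Langlands parameter.
\item If $v\nmid p$ and $K\supset\SL_2(\cO_v)$, then $2t(g\tau)=t(g)t(\tau)$ for $g\in G_F$ and $\tau\in I_v$.
\item Suppose the level at $q\nmid p$ is the Iwahori subgroup, with a character of its torus over the residue field. Let $\varpi$ be a uniformizer and $\mathrm{Fr}_\varpi$ a corresponding Frobenius lift. Then the Hecke operator of $\mat\varpi001$ is a root of $X^2-t(\mathrm{Fr}_\varpi)X+\omega\,\cyc^{-1}(\mathrm{Fr}_\varpi)$.
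\end{enumerate}

Decompose $\til M_{\til\delta}=\bigoplus_\rho\til M_\rho$ into generalized eigenspaces for $t$, indexed by semisimple Galois representations. Twisting by $\mu\in H^p$ sends $\til M_\rho$ to $\til M_{\rho\otimes\mu}$. The spherical Hecke algebra of $G(F_v)$ acts through $T_v^2$. So only those $\rho$ with
\[
\ad^0\rho\cong\eta\oplus\Ind\psi
\]
can contribute to members of $\Pi$. Let $\mathcal R$ be a set of representatives for the $H^p$-orbits of such $\rho$ with $\til M_\rho\neq0$. By Lemma \ref{unique}, the stabilizer of each is $\{1,\eta\}$. Let $\iota$ be the involution of $\til M_\rho$ given by $\eta$, and let $\til M_\rho^\pm$ be its eigenspaces. By Lemma \ref{restr}, the multiplicities of the members of $\Pi$ can be computed in the direct summand
\begin{equation}\label{decomp}
\bigoplus_{\rho\in\mathcal R}\til M_\rho^+\subset M_\delta .
\end{equation}
An element $g\in\til G(\A^p)$ with $\eta(\Nrd g)=-1$ exchanges $\til M_\rho^+$ and $\til M_\rho^-$.

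\begin{lem}\label{inj}
There is an injection $\mathcal R\to\Xi$, $\rho\mapsto\xi_\rho=(L,\Sigma_\rho,\psi)$, such that $\rho=\Ind\chi$ with $\chi/\chi^c=\psi$ and $\chi_w=\til\delta_v$ for all $w\in\Sigma_\rho$, $w\mid v$.
\end{lem}

\begin{proof}
Since $\rho\cong\rho\otimes\eta$, we can write $\rho=\Ind\chi$ with $\chi/\chi^c=\psi$. By (G1) we can choose $\Sigma_\rho$ as stated, and then $\delta_{\xi_\rho}=\til\delta^2\omega_p^{-1}=\delta$. Suppose that $\rho$ and $\rho'$ give the same datum. After replacing $\chi'$ by its conjugate if necessary, they give the same triple. Then $\chi'/\chi$ extends to a character $\mu$ of $G_F$ which is trivial at all $v\mid p$, and $\rho'=\rho\otimes\mu$. Comparing determinants gives $\mu^2=1$, so $\mu\in H^p$.
\end{proof}

Fix $\rho\in\mathcal R$. Let $J$ be the product of the groups $\SL_2(\cO_v)$ over the special places, and let $\cM=\til M_\rho^J$. The members of $\Pi$ are trivial at these places, so their multiplicities in $\til M_\rho^{\pm}$ can be computed in $\cM^\pm$. Assume $\cM\ne0$. Let $K=\prod K_v\supset J$ be a sufficiently small level with $\cM^K\neq0$ and $\eta(\Nrd K)=1$. Let $S$ consist of the places above $p$ and those where $K_v\neq\GL_2(\cO_v)$.

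Choose a surjection $(\ell_j):\cO_p^\times\to\Z_p^d$, and give $\Lambda=\cO_E[[z_1,\dots,z_d]]$ the weight $\til\delta\prod_j(1+z_j)^{\ell_j}$. Let $\T_\Lambda\subset\End\til S(K,\Lambda)$ be the $\Lambda$-algebra generated by the $t(g)$ and the $\til U_a$. It is finite and torsion free over $\Lambda$. So each irreducible component has a point whose weight is of finite order; such points are classical. It is reduced, because it acts semisimply in these weights and they are dense. Let $\T$ and $\mathbb S$ be the completions of $\T_\Lambda[1/p]$ and $\til S(K,\Lambda)[1/p]$ at the point $(\rho,\til\delta)$. Then $\T$ is reduced, $\mathbb S$ is finite free over $E[[z]]$, and $\mathbb S/(z)$ is an $E$-structure on $\cM^K$. Put $\overline\T=\T/(z)$, with maximal ideal $\m$. Conjugation by $\iota$ acts on these rings. It sends $t(g)$ to $\eta(g)t(g)$ and fixes the $\til U_a$.

\begin{prop}\label{patch}
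Assume that $\Sel(\xi_\rho)=0$, or that $\xi_\rho$ is regular and satisfies {\rm(H)}. Then $\mathbb S$ is free over $\T$, and $\overline\T$ is a complete intersection. Its tangent space is $\Sel(\xi_\rho)\subset H^1(F,\ad^0\rho)$, where a cocycle $c$ corresponds to the derivation with $t(g)\mapsto\tr(c(g)\rho(g))$. The involution $\iota$ acts on $\m/\m^2$ by $-1$.
\end{prop}

\begin{proof}
In Steps 1--4 we assume $\psi\neq1$. Then $\rho$ is absolutely irreducible, and $\psi_v\neq1,\cyc$ for all $v\mid p$ by Lemma \ref{selmer}. Put $r=\dim\Sel(\xi_\rho)$.

\emph{Step 1. Auxiliary primes.} Write $W=\ad^0\rho=\eta\oplus W'$, where $W'=\Ind\psi$ consists of the antidiagonal matrices. For $v\mid p$ let $\cL_v=H^1(G_v,\mathfrak b_v)$, where $\mathfrak b_v\subset W$ is the stabilizer of the line on which $G_v$ acts by $\til\delta_v$. For the other $v\in S$ let $\cL_v$ be the unramified classes. By Shapiro's lemma and class field theory, the associated Selmer group is
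\[
H^1_{\cL}=\Hom(\Gamma,E)\oplus\Sel(\xi_\rho),
\]
of dimension $d+r$. We apply the Greenberg--Wiles formula to $\eta$ and $W'$ separately. For each of them a place $v\mid p$ contributes $[F_v:\Q_p]$. A real place contributes $0$ for $\eta$ and $-1$ for $W'$. It follows that the dual Selmer group $H^1_{\cL^\perp}$ has dimension $r$ and lies in $H^1(G_{F,S},W'(1))$.

Suppose $r>0$, so that (H) holds and $W'$ is irreducible. Choose $g_0\in G_F\setminus G_L$ with $\cyc(g_0)=1$, and let $\Delta=\ker\rho\cap\ker\cyc$. The abelian group $G_L/\Delta$ acts on $W'(1)$ by non-trivial characters, so $H^1(G_F/\Delta,W'(1))=0$. Hence for a non-zero class $\phi\in H^1_{\cL^\perp}$ the set $\phi(\Delta)$ spans $W'(1)$. Some $g\in\Delta g_0$ therefore has $\phi(g)\neq0$ in the line $W/(g-1)W$. By induction we find $g_1,\dots,g_r\in\Delta g_0$ such that evaluation gives an isomorphism
\begin{equation}\label{dual}
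H^1_{\cL^\perp}\cong\bigoplus_iW/(g_i-1)W .
\end{equation}
Let $\pm\alpha_i$ be the eigenvalues of $\rho(g_i)$. For $n\geq1$ choose a set $Q_n$ of distinct primes $q_{1,n},\dots,q_{r,n}\notin S$, of norm $1$ modulo $p^n$, such that Frobenius elements at $q_{i,n}$ converge to $g_i$ in $G_{F,S}$. If $r=0$, then $Q_n$ is empty.

\emph{Step 2. The patched module.} Let $A=\Lambda[[y_1,\dots,y_r]]$ and $\mathfrak a=(z,y)$. Choose surjections $\log$ from the units at $q_{i,n}$ onto $\Z/p^n$. Let $S_n$ be the module of forms of slope zero over $A/((1+y_i)^{p^n}-1)_i$, with level $K$ away from $Q_n$ and with the character $\mat{a}{b}{c}{a'}\mapsto(1+y_i)^{\log(a/a')}$ of the Iwahori subgroup at $q_{i,n}$. It is free over this ring by (F3). Fix a non-principal ultrafilter $\mathcal U$ on the indices $n$. The words ``almost all $n$'' and all limits in $n$ refer to $\mathcal U$. Put
\[
\cS_k^\circ=\varprojlim_m\prod_{\mathcal U}S_n/(p^m,\mathfrak a^k),\qquad\cS_k=\cS_k^\circ[1/p].
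\]
The ultraproducts are flat, hence free, over the finite rings $A/(p^m,\mathfrak a^k)$, compatibly in $m$ and $k$. So $\cS_k$ is free over $E[[z,y]]/\mathfrak a^k$, possibly of infinite rank, and $\cS_{k+1}/\mathfrak a^k=\cS_k$.

Let $\mathcal G=\prod_nG_F$. It contains $G_F$ diagonally, and it acts on $\rho$ and $W$ through the homomorphism $\lim:\mathcal G\to G_{F,S}$. On the $\cS_k$ we have commuting operators $t(\gamma)$ for $\gamma\in\mathcal G$, the $\til U_a$, and operators $u_i$ given by (G4) at the primes $q_{i,n}$. Let $\mathcal H$ be the $A[1/p]$-algebra which they generate. Let $P_1\subset\cS_1$ be the generalized eigenspace for the eigenvalues $\tr\rho(\gamma)$, $\til\delta(a)$ and $\alpha_i$.

On $\cS_1$ the Iwahori--Hecke operators $s_i$ and $w_i$ of $\mat0110$ and $\mat01\varpi0$ also act. They commute with $t$ and the $\til U_a$. As the norm of $q_{i,n}$ tends to $1$, we have
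\[
s_i^2=1,\qquad w_i^2=\det\rho(g_i)=-\alpha_i^2,\qquad u_i=s_iw_i.
\]
Put $u_i'=s_iu_is_i=-\alpha_i^2u_i^{-1}$. The operator $\prod(1+s_i)$ is the trace to level $K$. So the common fixed space $\cS_1^{\rm old}$ of the $s_i$ is the finite-dimensional space $\til S(K,\cO_E)[1/p]$. On it $u_i+u_i'$ acts as $\lim T_{q_{i,n}}=t(g_i)$.

The operator $u_i-u_i'$ anticommutes with $s_i$ and commutes with the other $s_j$. So each common eigenspace of the $s_i$ is mapped into $\cS_1^{\rm old}$ by a product of some of the $u_i-u_i'$. It follows that
\[
\prod_i(u_i^2+\alpha_i^2)^2=\prod_iu_i^2(u_i-u_i')^2
\]
has finite rank. It is invertible on $P_1$. Hence $P_1$ has finite dimension and is the image of an element $e_0\in\mathcal H$ which is idempotent on $\cS_1$. The group generated by the $s_i$ permutes the $2^r$ generalized eigenspaces with $u_i=\pm\alpha_i$ simply transitively. The invariants in their sum form the generalized eigenspace of $(\rho,\til\delta)$ in $\cS_1^{\rm old}$. So the trace is an isomorphism $P_1\cong\mathbb S/(z)$.

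On $\cS_k$ the operator $e_0^2-e_0$ is nilpotent, so a polynomial in $e_0$ is an idempotent lifting $e_0$. Let $P_k$ be its image. Then $P=\varprojlim P_k$ is finite free over $E[[z,y]]$. By Nakayama's lemma the trace gives an isomorphism $P/(y)\cong\mathbb S$, under which $t(\gamma)$ becomes $t(\lim\gamma)$. Let $\cT\subset\End P$ be the $E[[z,y]]$-algebra generated by $\mathcal H$. It is a complete local ring of dimension $d+r$.

\emph{Step 3. The tangent space of $\cT$.} Call a function $c$ from $\mathcal G$ to a finite-dimensional $E$-vector space \emph{internal} if it takes values in a lattice $V^\circ$ and has the following property. For each $m$ there are continuous maps $c_{m,n}:G_{F,S\cup Q_n}\to V^\circ/p^m$ such that, for every $\gamma\in\mathcal G$, we have $c(\gamma)\equiv c_{m,n}(\gamma_n)$ for almost all $n$. Sums, translates and images under linear maps of internal functions are internal.

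For $f\in P_k^\circ=P_k\cap\cS_k^\circ$, the function $\gamma\mapsto t(\gamma)f$ is internal. Indeed, $P_k^\circ$ is a lattice stable under $t$, and $P_k^\circ/p^m$ is a finite subset of the ultraproduct. Choosing representatives embeds this set in $S_n/(p^m,\mathfrak a^k)$ for almost all $n$. Take $c_{m,n}(g)$ to be $t(g)f$ when this lies in the embedded set, and zero otherwise.

Now let $\partial:\cT\to E[\varepsilon]$ be a tangent vector. By the Artin--Rees lemma it factors through the image of $\cT$ in $\End P_k$ for some $k$. So the pseudocharacter $\partial\circ t$ is internal. As $\rho$ is absolutely irreducible, $\partial\circ t$ is the trace of a representation $\rho_\varepsilon=(1+\varepsilon c)\rho$ of $\mathcal G$, for a cocycle $c:\mathcal G\to W$ \cite{Ro}. The entries of $\rho_\varepsilon$ are linear combinations of translates of its trace, so $c$ is internal. We take the lattice $W^\circ$ to be Galois stable. For each $m$, the map $c_{m,n}$ is a cocycle for almost all $n$, since counterexamples would assemble to a counterexample in $\mathcal G$.

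For $v\in S$ there are only finitely many continuous cocycles $G_v\to W^\circ/p^m$. So $c|_{G_v}$ is continuous and reduces to $c_{m,n}|_{G_v}$ for almost all $n$. Its class lies in $\cL_v$:
\begin{itemize}
\item For $v\mid p$, choose $g'\in G_v$ with $\psi_v(g')\neq1$. By (G1), $G_v$ acts by $\chi_1$ on the image of $\rho_\varepsilon(g')-\chi_2(g')$. This image contains a lift of the $\til\delta_v$-line.
\item For $v$ special, (G3) shows that $\rho_\varepsilon(I_v)$ is scalar, so $c|_{I_v}=0$.
\item For the other $v$ we have $H^0(G_v,W(1))=0$, so every class is unramified.
\end{itemize}

Fix a generator of $\Z_p(1)$, and let $\tau_i\in\mathcal G$ consist of corresponding elements of inertia at the $q_{i,n}$. The tame relation gives $c(\tau_i)\in W^{g_i}$. Let $\phi$ be a cocycle with class in $H^1_{\cL^\perp}$ and values in the dual lattice. Apply the global reciprocity law to $c_{m,n}\cup\phi$. The terms at $S$ vanish, and those at infinity are killed by $2$. Up to a sign independent of $i$, the term at $q_{i,n}$ is the pairing of $c_{m,n}(\tau_{i,n})$ with the value of $\phi$ at Frobenius. In the limit we get
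\[
\sum_i\tr\bigl(c(\tau_i)\phi(g_i)\bigr)=0 .
\]
By \eqref{dual}, all $c(\tau_i)$ vanish. So $c_{m,n}$ factors through $G_{F,S}$ for almost all $n$. There are finitely many such cocycles, hence $c=c_0\circ\lim$ for a continuous cocycle $c_0$ with class in $H^1_{\cL}$.

We apply (G4) to two uniformizers whose ratio has $\log$ equal to $1$. It shows that $\partial(u_i)$ and $\partial((1+y_i)u_i)$ are both roots of the characteristic polynomial of $\rho_\varepsilon(g_i)$. They lift the same simple root $\alpha_i$. Hence $\partial(y_i)=0$, and the class of $c_0$ determines $\partial(u_i)$. By (G1) and $\psi_v\ne1$ it also determines $\partial\circ\chi_1$, and with it the $\partial(z_j)$. So the tangent space of $\cT$ injects into $H^1_{\cL}$.

\emph{Step 4. Conclusion for $\psi\neq1$.} We have $\dim H^1_{\cL}=d+r=\dim\cT$. So $\cT$ is regular with tangent space $H^1_{\cL}$. The module $P$ has depth $d+r$, so it is free over $\cT$ by the Auslander--Buchsbaum formula. Thus $\mathbb S$ is free over $\cT/(y)$. This ring equals $\T$, because the $u_i$ lie in $\T$ by Hensel's lemma. Therefore $\overline\T=\cT/(z,y)$ is a complete intersection. The condition $\partial(z)=0$ says that the component of $c_0$ in $\Hom(\Gamma,E)$ is unramified at $p$, that is, zero. So the tangent space of $\overline\T$ is $\Sel(\xi_\rho)$. For $c_0$ with values in $W'$, the function $\tr(c_0\rho)$ vanishes on $G_L$. Hence $\iota$ acts by $-1$.

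\emph{Step 5. The case $\psi=1$.} Here $\Sel(\xi_\rho)=0$, and there is a single place $v$ above $p$. We show that $\T=E[[z]]$, by Ribet's method as in \cite[\S1.5]{BC}. After twisting $t$ and $\chi_1$ by a constant character, we have $t\equiv1+\eta$ and $\chi_1\equiv1$ modulo $\m_\T$. Let $\mathcal K$ be the product of the algebraic closures of the function fields of $\T$. Then $t$ is the trace of a representation $\varrho=(\varrho_{ij})$ over $\mathcal K$, in which a fixed complex conjugation acts by $\mat100{-1}$. Each factor of $\varrho$ is irreducible, since each component of $\T_\Lambda$ has a classical point.

The entries $\varrho_{11}\equiv1$ and $\varrho_{22}\equiv\eta$ lie in $\T$, and $\varrho_{12}(g)\varrho_{21}(g')=\varrho_{11}(gg')-\varrho_{11}(g)\varrho_{11}(g')$. By irreducibility some linear combination of values of $\varrho_{21}$ is a unit of $\mathcal K$. So the values of $\varrho_{12}$ generate a finite $\T$-module $\mathcal B$, and $\varrho_{12}$ is continuous. We claim that $\varrho_{12}(G_v)$ generates $\mathcal B$. Otherwise a non-zero $\T$-linear map $\mathcal B\to E$ kills $\varrho_{12}(G_v)$. It yields a non-zero cocycle for $\eta$ which vanishes on $G_v$ and at complex conjugation. The group $H^1(G_{F,S},\eta)=\Hom(\Gamma,E)$ injects into $H^1(G_v,E)$, so this cocycle is a multiple of $\eta-1$, and hence zero. This proves the claim, and the same holds for $\varrho_{21}$.

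By (G1), each factor of $\varrho$ has a line on which $G_v$ acts by $\chi_1$. (Here $\chi_1\neq\chi_2$, as the weight varies.) By the claim this line is not a coordinate axis. After conjugating by a diagonal matrix, it is spanned by $(1,1)$. Then on $G_v$ the entries $\varrho_{12}=\chi_1-\varrho_{11}$ and $\varrho_{21}=\chi_1-\varrho_{22}$ lie in $\m_\T$. By the claim, $\varrho$ is a deformation of $1\oplus\eta$ to $\T$.

In the basis $(1,1),(1,-1)$, the reduction of $\varrho$ is $\Ind 1$, and $\varrho|_{G_v}$ is upper triangular with first entry $\chi_1$. A tangent vector of $\overline\T$ thus gives a class in $H^1(G_{F,S},\eta\oplus\Ind1)$. Its first component is unramified at $p$ and its second lies in $\Sel(\xi_\rho)$. Both vanish, so the tangent vector is zero on $t$ and $\chi_1$. Hence $\overline\T=E$ and $\T=E[[z]]$.
\end{proof}

If we shrink $K$, then the old space $\cM^K$ is a non-zero direct summand of the new one. So under the hypotheses of the proposition $\overline\T$ is independent of $K$, and it acts on $\cM$.

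\begin{lem}\label{multone}
Under the hypotheses of Proposition \ref{patch}, each $\pi\in\Pi$ has multiplicity at most one in $\cM[\m]$.
\end{lem}

\begin{proof}
Let $\til\pi$ be an irreducible subquotient of $\til M_\rho$ whose restriction contains $\pi$. By (G2), $\rho$ determines the semisimple parameter of each $\til\pi_v$. As $\pi$ has no Steinberg factor, $\til\pi$ is unique. It contains $\pi$ once, by Theorem \ref{LL}(a),(b).

There is an idempotent $e=\bigotimes e_v$ with $e\til\pi\neq0$ and $\dim e\til\pi'\le1$ for all irreducible $\til\pi'$. If $\til\pi_v$ is a twist of a spherical representation, take the idempotent of the corresponding character of $\GL_2(\cO_v)$. At the other places where $B_v$ is split, the Bernstein component of $\til\pi_v$ consists of generic representations with a common conductor. There take the projector onto their new vectors. If $B_v$ is a division algebra, restriction to the units of the maximal order is multiplicity free by Clifford theory. There take a primitive idempotent of a constituent.

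Choose $K$ so that $e$ has level $K$. By multiplicity one and strong multiplicity one for $\til G$, the fibres of the $\T_\Lambda$-module $e\til S(K,\Lambda)[1/p]$ at points with weight of finite order have dimension at most one. So its generic rank is at most one on each component. The module $e\mathbb S$ is a summand of $\mathbb S$, so it is free over $\T$, of rank at most one. As $\overline\T$ is Gorenstein, $\dim e\cM[\m]\le1$.
\end{proof}

\section{Classification of $L$-indistinguishable forms}

\begin{thm}\label{eig}
Let $\xi$ be a regular CM datum satisfying {\rm(H)}, and let $\pi\in\Pi(\xi)$. Then $m^{\rm eig}(\pi,\delta_\xi)$ equals $1$ if $\langle\xi,\pi\rangle=1$, and equals $\dim\Sel(\xi)$ if $\langle\xi,\pi\rangle=-1$.
\end{thm}

\begin{proof}
We use the notation of Section 4. By Lemma \ref{unique} we have $\Xi=\{\xi\}$. By Proposition \ref{plus} and Lemma \ref{inj}, $\mathcal R$ consists of one representation $\rho$, and $\cM\neq0$. The spaces $\cM^K$ are free, hence injective, over the Gorenstein ring $\overline\T$. So there are canonical isomorphisms
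\begin{equation}\label{graded}
\cM[\m^{i+1}]/\cM[\m^i]\cong\Hom(\m^i/\m^{i+1},\cM[\m]),
\end{equation}
compatible with $\iota$ and the Hecke operators. Let $a_\pm$ be the multiplicity of $\pi$ in $\cM[\m]^\pm$. Lemma \ref{multone} gives $a_++a_-\leq1$. Let $\eta(\Nrd g)=-1$. Then Theorem \ref{stab}, \eqref{decomp} and \eqref{graded} give
\[
\langle\xi,\pi\rangle=m(\pi,\delta)-m(\pi^g,\delta)=(a_+-a_-)\tr(\iota|\overline\T).
\]
The ring $\T$ is reduced and free over $E[[z]]$. So $\tr(\iota|\overline\T)$ is the number of fixed points of $\iota$ on its geometric generic fibre, and is not negative. Hence $(a_+,a_-)$ is $(1,0)$ if $\langle\xi,\pi\rangle=1$, and is $(0,1)$ otherwise.

By the Chebotarev theorem, the eigenforms for $G$ in $\cM^+$ are the vectors killed by the ideal $\mathfrak n\subset\overline\T$ generated by the elements $t(\gamma)^2-\tr(\rho(\gamma))^2$, for $\gamma\in G_F$, and $\til U_a^2-\til\delta(a)^2$. We claim that $\mathfrak n=\m^2$. The generators are elements of $\m$ fixed by $\iota$, so they lie in $\m^2$.

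Conversely, fix $g_0\notin G_L$. For $\gamma\in\ker\rho$, the element $t(\gamma g_0)$ lies in $\m$ and its square lies in $\mathfrak n$. Its class in $\m/\m^2$ is the linear form
\[
c\longmapsto\tr\bigl(c(\gamma)\rho(g_0)\bigr)+\tr\bigl(c(g_0)\rho(g_0)\bigr)
\]
on $\Sel(\xi)$. As in Step 1 above, $c(\ker\rho)$ spans $W'$ for each non-zero class $c$. So these linear forms make up a coset of a subgroup which spans $\m/\m^2$. Such a coset is Zariski dense, so the squares of its elements span $\Sym^2(\m/\m^2)$. The claim follows from Nakayama's lemma.

Thus $m^{\rm eig}(\pi,\delta)$ is the multiplicity of $\pi$ in $\cM[\m^2]^+$. By \eqref{graded} and Proposition \ref{patch}, this is $a_++a_-\dim\Sel(\xi)$.
\end{proof}

\begin{thm}\label{main}
Let $\Pi$ be an $L$-packet, $\delta$ a continuous character of $F_p^\times$, and $\Xi$ the set of CM data with $\Pi(\xi)=\Pi$ and $\delta_\xi=\delta$.
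\begin{enumerate}
\item If $\Xi$ is empty, then either all members of $\Pi$ occur at $\delta$ or none does.
\item Suppose $\Xi$ is not empty, and let $\pi\in\Pi$.
\begin{enumerate}[\rm(a)]
\item If $\langle\xi,\pi\rangle=1$ for some $\xi\in\Xi$, then $\pi$ occurs at $\delta$.
\item If $\Sel(\xi)\neq0$ for some $\xi\in\Xi$ satisfying {\rm(H)}, then $\pi$ occurs at $\delta$.
\item If $\langle\xi,\pi\rangle=-1$ and $\Sel(\xi)=0$ for all $\xi\in\Xi$, then $\pi$ does not occur at $\delta$.
\end{enumerate}
\end{enumerate}
\end{thm}

\begin{proof}
(1) Suppose that some $\xi$ with $\delta_\xi=\delta$ has $\langle\xi,\cdot\rangle\neq0$ on $\Pi$. Since $\xi\notin\Xi$, the members of $\Pi$ have a Steinberg factor, and they all occur by Proposition \ref{stein}. If there is no such $\xi$, then $m(\cdot,\delta)$ is constant on $\Pi$ by Theorem \ref{stab}.

(2a) This is Proposition \ref{plus}.

(2b) For regular $\xi$ this follows from Theorem \ref{eig}. Let $\xi=(L,\Sigma,\psi)$ be irregular. If $d=1$, then $\psi_p^2=1$ by Lemma \ref{codim}, so $\xi'=(L,\overline\Sigma,\psi)$ also lies in $\Xi$. As $\Theta_{\xi'}=-\Theta_\xi$, part (a) applies to one of the two.

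If $d\geq2$, consider the set $D\ni\xi$ of Lemma \ref{selmer}. Its components have codimension at most one in $\cX$, so by Lemma \ref{codim} the regular data are dense in $D$. Let $\xi'\in D$ be regular. A constituent of $V_\pi(\xi')$ either lies in $\Pi(\xi')$ or has a Steinberg factor. It occurs at $\delta_{\xi'}$ by Theorem \ref{eig} in the first case and by Proposition \ref{stein} in the second. Hence $\xi'\in Z_\pi$. Lemma \ref{closed} now gives $D\subset Z_\pi$, so $\pi$ occurs at $\delta$.

(2c) By Lemma \ref{unique}, all data in $\Xi$ have the same field $L$. Let $\eta(\Nrd g)=-1$. Theorem \ref{stab} gives
\[
m(\pi^g,\delta)-m(\pi,\delta)=\#\Xi .
\]
For each $\rho\in\mathcal R$ with $\cM\ne0$, Proposition \ref{patch} gives $\m=0$. So $\pi$ has multiplicity at most one in $\til M_\rho$, by Lemma \ref{multone}. From \eqref{decomp} and Lemma \ref{inj} we obtain
\[
m(\pi^g,\delta)+m(\pi,\delta)\le\#\mathcal R\le\#\Xi .
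\]
Therefore $m(\pi,\delta)=0$.
\end{proof}

\section{Consequences}\label{cons}

In positive slope, conjugate tame levels cannot be distinguished by their Hecke eigenvalues.

\begin{cor}\label{pos}
Let $S$ be a finite set of finite places prime to $p$. Let $e_1$ and $e_2$ be idempotents which are spherical outside $S$ and conjugate under $\prod_{v\in S}\til G(F_v)$. Then $\D(e_1)$ and $\D(e_2)$ have the same points of positive slope. At each such point the generalized eigenspaces of overconvergent forms have the same dimension.
\end{cor}

\begin{proof}
The dimension at $(\lambda,\delta)$ is $\sum_\pi m(\pi,\delta)\dim e_i\pi$, summed over the $\pi$ with eigenvalues $\lambda$. By Theorem \ref{stab}, $m(\cdot,\delta)$ is invariant under conjugation.
\end{proof}

Now consider the situation of \cite[\S4]{L1}. There $F=\Q$, the algebra $B$ is ramified at one prime $q$, and $\{\tau_1,\tau_2\}$ is a local $L$-packet of $G(\Q_q)$. The idempotent $e_i$ is spherical away from $q$, and at $q$ it singles out $\tau_i$. A system of eigenvalues $\lambda$ determines a spherical representation $\pi_\lambda$ away from $pq$. The pair $(\lambda,\delta)$ lies on $\D(e_i)$ if and only if $\pi_\lambda\otimes\tau_i$ occurs at $\delta$. The main theorem of \cite{L1} says that certain classical CM points of critical slope lie on both eigenvarieties. We can now compare the two completely.

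\begin{cor}
In this situation, a pair $(\lambda,\delta)$ lies on exactly one of $\D(e_1)$ and $\D(e_2)$ if and only if there is a CM datum $\xi=(L,\Sigma,\psi)$ with
\[
\pi_\lambda\otimes\tau_1\in\Pi(\xi),\qquad\delta=\delta_\xi,\qquad\psi_p^2\neq1,\qquad\Sel(\xi)=0.
\]
Every other point of either eigenvariety, in particular every point of positive slope, lies on both.
\end{cor}

\begin{proof}
Condition (H) holds over $\Q$. We apply Theorem \ref{main} to the packet of the $\pi_\lambda\otimes\tau_i$. If $\Xi$ is empty, then both representations occur or neither does. If $\xi\in\Xi$ has $\psi_p^2=1$, then $\Xi$ contains two data of opposite sign, and both occur. Otherwise $\xi$ is regular and $\Xi=\{\xi\}$. The two representations have opposite signs, so one of them occurs, and the other does so if and only if $\Sel(\xi)\neq0$.
\end{proof}

Finally we show that case (2b) of Theorem \ref{main} always arises.

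\begin{prop}
For all $F$, $B$ and $p$ there are CM data satisfying {\rm(H)} with $\Sel(\xi)\neq0$. If $d\geq2$, there is a family of regular such data of dimension at least $d-1$. At each of these all members of the packet give rise to eigenforms of slope zero, although $m(\cdot,\delta_\xi)$ is not constant on the packet.
\end{prop}

\begin{proof}
Choose $L$ split above $p$, non-split where $B$ ramifies, and ramified at some finite place prime to $p$. The last condition ensures (H). By the Grunwald--Wang theorem there is a Hecke character of $L$ of finite order with any prescribed components of finite order at finitely many places. Restricting a suitable one to $\A^1_{L,f}$ gives a CM datum with $\psi\neq1$ and $\psi_v=1$ for all $v\mid p$. By Lemma \ref{selmer}, the set $D$ in its family is not empty and has dimension at least $d-1$. For $d\geq2$ the regular data are dense in $D$ by Lemma \ref{codim}. Now apply Theorems \ref{eig} and \ref{stab}.
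\end{proof}

\begin{rem}
In view of the anticyclotomic main conjecture \cite{HT,Hi2}, the set $D$ should be the zero locus of the anticyclotomic Katz $p$-adic $L$-function of $(L,\Sigma)$. We neither use nor prove this here.
\end{rem}

\end{document}
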